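\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\KL}[2]{D\left({#1}\,\|\,{#2}\right)}
\newcommand{\avg}[1]{\langle{#1}\rangle}
\newcommand{\ZI}{Z_{\mathrm{Ising}}}
\newcommand{\EO}{\mathrm{EO}}

\title{On Sublinear-Time Counting for the Ising Model\\ at All Temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The free energy per site of a ferromagnetic Ising model on a bounded-degree graph can be estimated within $\epsilon$ by inspecting a part of the graph whose size depends only on $\epsilon$ and the degree. The known methods that work at every temperature read whole neighborhoods of radius about $1/\epsilon$, so their cost is exponential in $1/\epsilon$.

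We show that the exponential cost is unnecessary. On graphs of maximum degree $\Delta$, each of the following can be estimated within $\epsilon$ with $(\Delta/\epsilon)^{O(\log(\Delta/\epsilon))}$ queries and time:
\begin{itemize}
\item the free energy per site of the ferromagnetic Ising model, uniformly in the temperature and with no external field required;
\item the ground-state energy per site of the quantum ferromagnetic Ising model in a transverse field;
\item the entropy per vertex of Eulerian orientations.
\end{itemize}
The algorithms sample by exchanging paths between pairs of configurations. We prove that one round of exchanges contracts relative entropy by a constant factor, whatever the correlation length. Logarithmically many rounds therefore suffice, and a round can be evaluated at a vertex by following a single path.
\end{abstract}

\section{Introduction}

A sublinear-time algorithm sees a large graph $G$ only through queries. It can pick a random vertex, and it can ask for the neighbors of a vertex. Such an algorithm cannot approximate a partition function $Z$ within a constant factor, but it may be able to estimate the \emph{free energy per site} $\frac1n\log Z$ within an additive error $\epsilon$. There are two measures of how local this task is.
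\begin{itemize}
\item Radius: how far from the sampled vertices the algorithm has to look.
\item Query complexity: how many vertices it has to look at.
\end{itemize}
On graphs of maximum degree $\Delta$, radius $r$ gives query complexity $\Delta^{O(r)}$ per sampled vertex. For some quantities one can do exponentially better. The number of connected components~\cite{CRT} and the logarithm of the number of spanning trees~\cite{LO} can both be estimated within $\epsilon n$ with $\mathrm{poly}(\Delta/\epsilon)$ queries. The first algorithm uses a truncated search, and the second uses random walks and the matrix-tree theorem. Neither tool directly applies to an interacting spin system.

\vspace{6pt}
\noindent\textbf{Question 1:} \emph{Can the free energy of the ferromagnetic Ising model be estimated at all temperatures with a number of queries subexponential in $1/\epsilon$?}

With access to the whole graph, Jerrum and Sinclair~\cite{JS} approximate this partition function in polynomial time. Locality of the free energy is known for general spin systems at high temperature~\cite{BCKL}, and for the Ising model on locally tree-like graphs at all temperatures~\cite{DM}. For arbitrary graphs and temperatures, the best bound we know of comes from the Lee--Yang theorem~\cite{LY}. One adds a field of strength about $\epsilon$ and truncates the Taylor series of $\log Z$, whose coefficients are sums over connected subgraphs~\cite{Bar,PR,LSS}. This takes
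\[
\Delta^{O(\epsilon^{-1}\log\epsilon^{-1})}
\]
queries. A theorem of Lee--Yang type also underlies the locality of the entropy of Eulerian orientations~\cite{BBC}.

The radius used by this method is nearly optimal. At zero temperature, a disjoint union of cycles of length $\ell$ has free energy $(\log 2)/\ell$ per site. Distinguishing length $\ell$ from length $2\ell$ already takes radius $\Omega(1/\epsilon)$.

\vspace{6pt}
\noindent\textbf{Question 2:} \emph{Can one sample locally at a cost subexponential in the correlation length?}

Algorithms based on correlation decay, such as that of Lelarge and Zhou for matchings~\cite{LZ}, expand a recursion whose depth is at least the correlation length. Simulating a local process backwards in time, in the manner of Nguyen and Onak~\cite{NO}, gives a bound exponential in the duration of the process. To improve on these we want a process with very few rounds, each of which carries information over a long distance while making each vertex depend on few others.

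Exchanging parts of two configurations is a natural candidate. Swendsen and Wang~\cite{SW} exchange clusters between replicas at different temperatures, and Houdayer~\cite{Hou} does so at equal temperatures. Rabinovich, Sinclair and Wigderson~\cite{RSW} study crossovers of matchings along alternating paths. Entropy methods for related recombination processes were developed in~\cite{CS,CP}. We take the exchange move from this literature. What we add is a contraction estimate for it.

\subsection{Our results}
We answer Question 1 in the affirmative. We do the same for Question 2 in a class of models whose disagreements form paths, which we call \emph{path systems} (Definition~\ref{def:system}). A parameter $h\in(0,1]$ penalizes defects in such a system, and $1/h$ plays the role of the correlation length.

\paragraph{Main results:}
\begin{itemize}
\item For every ferromagnetic Ising model on a graph of maximum degree $\Delta$, with zero or nonnegative external fields, the free energy per site can be estimated within $\epsilon$ with
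\[
(\Delta/\epsilon)^{O(\log(\Delta/\epsilon))}
\]
queries and time (Theorem~\ref{thm:ising}). The constant in the exponent is absolute.
\item Every path system has a local sampler with relative entropy at most $\gamma$ per node, at a cost quasi-polynomial in $\Delta/(h\gamma)$ (Theorem~\ref{thm:sample}). Its free energy can be estimated at a similar cost (Theorem~\ref{thm:count}).
\end{itemize}
These bounds are quasi-polynomial. We do not know whether polynomially many queries suffice for the Ising model.

\paragraph{Technical results:}
The analysis rests on two inequalities for relative entropy.
\begin{itemize}
\item Take approximate samples at two parameters whose ratio is a fixed constant close to $1$, and exchange paths between them. The error of the output is at most $2/3$ of the sum of the two input errors (Theorem~\ref{thm:contraction}).
\item The chain rule divides relative entropy among the nodes of a decision tree. This division is stable under a small change of measure, with constants independent of the depth of the tree (Lemma~\ref{lem:stability}).
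\end{itemize}

\paragraph{Further applications:}
The same bound on queries and time holds for:
\begin{itemize}
\item the ground-state energy per site of the ferromagnetic transverse-field Ising model, estimated by a classical algorithm (Corollary~\ref{cor:quantum});
\item the entropy per vertex of Eulerian orientations, which for $4$-regular graphs is the residual entropy of ice (Theorem~\ref{thm:ice}).
\end{itemize}

\subsection{Organization of the paper}
Section~\ref{sec:model} defines path systems and crossovers. Section~\ref{sec:contraction} proves the two entropy inequalities. Section~\ref{sec:local} builds the local sampler and the estimator. Section~\ref{sec:applications} treats the Ising models and Eulerian orientations.

\section{Models and Definitions}\label{sec:model}

\paragraph{Notation for Distributions:}
Logarithms are natural. For distributions $P,Q$ on a finite set, $\KL{P}{Q}=\sum_xP(x)\log\frac{P(x)}{Q(x)}$ is the relative entropy, and $Pf$ is the mean of a function $f$ under $P$. A random variable written inside $\KL{\cdot}{\cdot}$ stands for its law. Shannon entropy is denoted by $H$. Throughout, $\Delta\ge2$ and $\epsilon,\gamma\in(0,1/2]$.

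\paragraph{The Query Model:}
We use the bounded-degree model~\cite{GR}. The algorithm knows the vertex set $\{1,\dots,n\}$ and the degree bound $\Delta$. A query at a vertex returns its incident edges, together with the parameters attached to the vertex and to these edges. The \emph{cost} of an algorithm is its number of queries plus its running time. Arithmetic operations, elementary functions and uniform random choices take unit time. To \emph{estimate} a quantity within $\epsilon$ is to output a number that is within $\epsilon$ of it with probability at least $2/3$. Taking medians makes the failure probability any small constant.

\paragraph{Path Systems:}
The following models are Holant problems in which the two halves of an edge may disagree at a price. Relaxations of this kind appear in McQuillan's work on windable functions~\cite{McQ}.

\begin{definition}[path systems]\label{def:system}
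A \emph{path system} consists of a loopless graph on $n$ \emph{nodes} with maximum degree at most $\Delta$, and a distribution at each node. The half-edges are called \emph{ports}, and the two ports of an edge are \emph{partners}. Node $v$ has a nonempty set $\Omega_v$ of \emph{states}, which are assignments of bits to its ports, and a positive probability distribution $\pi_v$ on $\Omega_v$. We require that
\[
\text{any two states in $\Omega_v$ differ in at most two ports.}
\]
A \emph{configuration} is an element $x\in\prod_v\Omega_v$. An edge is \emph{broken} in $x$ if its two ports carry different bits, and $b(x)$ is the number of broken edges. For $h>0$, define
\[
Z(h)=\sum_xh^{b(x)}\prod_v\pi_v(x_v),
\qquad
\mu_h(x)=\frac{h^{b(x)}}{Z(h)}\prod_v\pi_v(x_v).
\]
\end{definition}

In particular, $\mu_1$ is a product distribution and $Z(1)=1$. Every $\Omega_v$ has at most $q=(\Delta+1)^2$ elements. We fix a state $o_v$ of maximum probability under $\pi_v$. A query at $v$ returns $\Omega_v$, $\pi_v$ and the partners of the ports of $v$.

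\paragraph{Crossovers:}
Let $X,Y$ be configurations. A port \emph{disagrees} if its bits in $X$ and $Y$ differ. An edge is a \emph{link} if both of its ports disagree. The \emph{components} of $(X,Y)$ are the connected components of the graph formed by all the nodes and the links. Each node has at most two disagreeing ports, so a component is a cycle or a path, possibly a single node.

An \emph{end} of a component $C$ is an edge with exactly one disagreeing port, where that port belongs to a node of $C$. A component has at most two ends. Each end is broken in exactly one of $X$ and $Y$. Let $b_C(X)$ and $b_C(Y)$ count the ends of $C$ broken in $X$ and in $Y$.

Suppose we exchange the states of $X$ and $Y$ on $C$. The set of disagreeing ports is unchanged, and so is the product $\prod_v\pi_v(X_v)\pi_v(Y_v)$. Each end of $C$ becomes broken in the other configuration. Every other edge keeps its status, broken or unbroken, in both configurations. Hence the exchange multiplies $\mu_h(X)\mu_{h'}(Y)$ by
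\begin{equation}\label{eq:swap}
(h'/h)^{\,b_C(X)-b_C(Y)}.
\end{equation}

\begin{definition}[crossover]\label{def:crossover}
The \emph{$(h,h')$-crossover} of $X$ and $Y$ is the random configuration $W$ obtained as follows. Independently on each component $C$, it copies $X$ or $Y$, with probabilities proportional to
\[
h^{b_C(X)}(h')^{b_C(Y)}\qquad\text{and}\qquad h^{b_C(Y)}(h')^{b_C(X)},
\]
respectively.
\end{definition}

By~\eqref{eq:swap}, if $X\sim\mu_h$ and $Y\sim\mu_{h'}$ are independent, then $W\sim\mu_h$.

\section{Entropy Contraction by Crossovers}\label{sec:contraction}

This section describes what a crossover does to inputs that are only approximate samples.

\begin{theorem}\label{thm:contraction}
Let $|\log(h'/h)|\le1/4000$. Let $X,Y$ be independent random configurations of a path system, with arbitrary laws, and let $W$ be their $(h,h')$-crossover. Then
\[
\KL{W}{\mu_h}\le\frac23\Big(\KL{X}{\mu_h}+\KL{Y}{\mu_{h'}}\Big).
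\]
\end{theorem}

We will read each component bit by bit, and use the chain rule to divide relative entropy between the bits that go to $W$ and the bits that are discarded. When $h=h'$, symmetry gives $W$ exactly half. When $h\ne h'$, the symmetry is broken only by the factor~\eqref{eq:swap}, which is close to $1$ however long the component is. The next lemma shows that such a factor changes the division only slightly.

\subsection{The Stability Lemma}

Let $R,Q$ be positive probability distributions on the leaves of a finite rooted tree. For a tree node $x$, let $R(x)$ be the total probability of the leaves below $x$. If $x$ is internal, let $R_x$ be the distribution on its children given by $R_x(y)=R(y)/R(x)$. Define $Q(x)$ and $Q_x$ in the same way. For a set $S$ of internal nodes, put
\[
D_S(R\,\|\,Q)=\sum_{x\in S}R(x)\,\KL{R_x}{Q_x}.
\]
When $S$ contains all internal nodes, this equals $\KL{R}{Q}$.

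\begin{lemma}[stability lemma]\label{lem:stability}
Let $\varphi$ be a function on the leaves with values in $[-1,1]$. Let $R^\theta$ and $Q^\theta$ be the probability distributions proportional to $\mathrm{e}^{\theta\varphi}R$ and $\mathrm{e}^{\theta\varphi}Q$. For every $S$ and every real $\theta$,
\[
\left|D_S(R^\theta\,\|\,Q^\theta)-D_S(R\,\|\,Q)\right|\le\left(\mathrm{e}^{200|\theta|}-1\right)\KL{R}{Q}.
\]
\end{lemma}

\begin{proof}
For numbers $f_x$ indexed by the internal nodes, write $\avg{f}=\sum_xR(x)f_x$. Let $K_x=\KL{R_x}{Q_x}$ and $D=\avg{K}=\KL{R}{Q}$. Let $v(x)$ and $u(x)$ be the conditional means of $\varphi$ over the leaves below $x$, under $R$ and $Q$ respectively. Thus $R_xv=v(x)$ and $Q_xu=u(x)$. The difference $d=v-u$ takes values in $[-2,2]$ and vanishes at the leaves.

\begin{claim}\label{claim:drift}
$\sum_xR(x)\,|R_xd-Q_xd|\le170D$.
\end{claim}

We first deduce the lemma from the claim. At $\theta=0$, the logarithmic derivatives of $R^\theta(x)$, $R^\theta_x(y)$ and $Q^\theta_x(y)$ are $v(x)-v(\mathrm{root})$, $v(y)-v(x)$ and $u(y)-u(x)$. Define
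\[
k_x(y)=R_x(y)\log\frac{R_x(y)}{Q_x(y)}-R_x(y)+Q_x(y).
\]
These numbers are nonnegative and sum to $K_x$. Differentiating gives
\begin{align*}
\frac{\mathrm{d}}{\mathrm{d}\theta}\Big|_{\theta=0}\KL{R^\theta_x}{Q^\theta_x}
&=\sum_yR_x(y)\big(v(y)-v(x)\big)\log\frac{R_x(y)}{Q_x(y)}-(R_xu-Q_xu)\\
&=\sum_yk_x(y)\big(v(y)-v(x)\big)+(R_xd-Q_xd).
\end{align*}
The derivative of $R^\theta(x)\KL{R^\theta_x}{Q^\theta_x}$ is therefore at most $R(x)\left(4K_x+|R_xd-Q_xd|\right)$ in absolute value. Sum over $S$ and apply the claim. The same computation applies with $(R^\theta,Q^\theta)$ in place of $(R,Q)$, so for every $\theta$,
\[
\left|\frac{\mathrm{d}}{\mathrm{d}\theta}D_S(R^\theta\,\|\,Q^\theta)\right|\le200\,\KL{R^\theta}{Q^\theta}.
\]
Taking $S$ to be all internal nodes gives $\KL{R^\theta}{Q^\theta}\le\mathrm{e}^{200|\theta|}D$. Substituting this bound and integrating proves the lemma.
\end{proof}

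The proof of the claim is a Bellman-function argument, a method familiar from martingale inequalities~\cite{NT}.

\begin{proof}[Proof of Claim~\ref{claim:drift}]
Write $\Var_x$ for the variance under $R_x$. If $f$ takes values in an interval of length $c$, then
\begin{equation}\label{eq:hellinger}
|R_xf-Q_xf|\le cK_x+2\sqrt{K_x\Var_xf}.
\end{equation}
To see this, center $f$ so that $R_xf=0$ and write
\[
Q_x-R_x=\big(\sqrt{Q_x}-\sqrt{R_x}\big)^2+2\sqrt{R_x}\big(\sqrt{Q_x}-\sqrt{R_x}\big).
\]
Then apply Cauchy--Schwarz and the standard bound $\sum_y\big(\sqrt{Q_x(y)}-\sqrt{R_x(y)}\big)^2\le K_x$.

Let $g=2-v^2$, which takes values in $[1,2]$, and let $\Phi=d^2/g$. For an internal node $x$, define
\[
a_x=\frac{d(x)}{g(x)},\qquad
\lambda_x=R_xu-Q_xu,\qquad
G_x=a_x^2\,\Var_xv+\tfrac12\Var_x(d-a_xg).
\]
Note that $|a_x|\le2$, that $R_xd=d(x)-\lambda_x$, and that $R_xg=g(x)-\Var_xv$. At each child $y$ of $x$ we have the identity
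\[
\Phi(y)=2a_xd(y)-a_x^2g(y)+\frac{(d(y)-a_xg(y))^2}{g(y)}.
\]
Averaging it under $R_x$ and using $g\le2$ gives
\[
R_x\Phi-\Phi(x)\ge G_x-2a_x\lambda_x.
\]
Multiply by $R(x)$ and sum over $x$. Since $\Phi$ vanishes at the leaves, the left side telescopes to $-\Phi(\mathrm{root})\le0$. Hence
\begin{equation}\label{eq:bellman}
\avg{G}\le2\avg{|a\lambda|}.
\end{equation}

The map $t\mapsto2-t^2$ is $2$-Lipschitz on $[-1,1]$, so $\Var_xg\le4\Var_xv$. It follows that
\begin{equation}\label{eq:vard}
\Var_xd\le2\Var_x(d-a_xg)+8a_x^2\Var_xv\le8G_x.
\end{equation}
Applying~\eqref{eq:hellinger} to $u=v-d$ with $c=2$, we get
\[
|a_x\lambda_x|\le4K_x+2\sqrt{K_x}\left(|a_x|\sqrt{\Var_xv}+2\sqrt{\Var_xd}\right)\le4K_x+14\sqrt{K_xG_x}.
\]
By~\eqref{eq:bellman} and Cauchy--Schwarz, $\avg{G}\le8D+28\sqrt{D\avg{G}}$, and so $\sqrt{\avg{G}}\le29\sqrt D$. Finally, apply~\eqref{eq:hellinger} to $d$ with $c=4$ and use~\eqref{eq:vard}:
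\[
\sum_xR(x)\,|R_xd-Q_xd|\le4D+2\sqrt{8D\avg{G}}\le170D.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:contraction}}

Write $\mu=\mu_h$, $\nu=\mu_{h'}$ and $\delta=|\log(h'/h)|$. Both $\mu$ and $\nu$ have full support, so both sides of the inequality are continuous in the laws of $X$ and $Y$. We may therefore assume that these laws have full support too.

\subsubsection{The exploration}
We reveal $X$, $Y$ and $W$ in phases, one component per phase. Fix an order on the nodes and ports. Initially no node is finished and no port is inspected. A phase runs as follows.
\begin{itemize}
\item A fresh fair coin decides which of $X,Y$ is called \emph{first} in this phase. The other is called \emph{second}. To \emph{inspect} a port is to read its bit in the first configuration and then in the second. A port that has already been inspected is not read again.
\item Let $C$ consist of the smallest unfinished node. While $C$ has an unfinished node, take the smallest one and inspect its ports. For each of its disagreeing ports, inspect the partner, and if the partner disagrees too, add the node of the partner to $C$. Then declare the current node finished.
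\item Now $C$ is a component of $(X,Y)$. Make the random choice of Definition~\ref{def:crossover} on $C$. Set $\xi=+$ if $W$ copies the first configuration, and $\xi=-$ if it copies the second.
\end{itemize}
The ports outside $C$ that are read during the phase all agree. Thus the following invariant holds between phases:
\begin{equation}\label{eq:invariant}
\text{an inspected disagreeing port lies at a finished node, and its partner is inspected.}
\end{equation}

Fix a phase and condition on the \emph{history}, which consists of all bits and random choices of the earlier phases. The \emph{transcript} $\tau$ is the sequence of bits read in the current phase. Let $P_+$ and $P_-$ be its conditional laws when $X$ is first and when $Y$ is first. Let $Q_+$ and $Q_-$ be the corresponding laws when $(X,Y)$ is drawn from $\mu\times\nu$, conditioned on the same history. Let $\kappa(\tau)\in[-2,2]$ be the number of ends of $C$ broken in the first configuration minus the number broken in the second.

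\begin{claim}\label{claim:tilt}
$Q_-(\tau)=(h'/h)^{\kappa(\tau)}Q_+(\tau)$.
\end{claim}

In particular, the four laws have the same support. We regard it as the set of leaves of a tree whose nodes are the prefixes of transcripts. Let $S_1$ and $S_2$ be the sets of internal nodes at which the next bit is read from the first and from the second configuration.

Put $\bar P=(P_++P_-)/2$, $\bar Q=(Q_++Q_-)/2$ and $F=\bar P/\bar Q$. The transcript has law $\bar P$. By Claim~\ref{claim:tilt} and Definition~\ref{def:crossover}, given $\tau$, the sign $\xi$ is chosen with probability proportional to $Q_\xi(\tau)$, whatever the fair coin showed. So the pair $(\xi,\tau)$ has law $\frac12F(\tau)Q_\xi(\tau)$. Define
\[
m_\xi=Q_\xi F,\qquad R_\xi(\tau)=\frac{F(\tau)Q_\xi(\tau)}{m_\xi}.
\]
Then $\xi$ has law $m_\xi/2$, and $R_\xi$ is the law of $\tau$ given $\xi$. We attach two numbers to the phase:
\begin{align*}
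I&=\tfrac12\KL{P_+}{Q_+}+\tfrac12\KL{P_-}{Q_-},\\
J&=\tfrac12m_+D_{S_1}(R_+\,\|\,Q_+)+\tfrac12m_-D_{S_2}(R_-\,\|\,Q_-).
\end{align*}
Write $I_i$ and $J_i$ for their values in phase $i$. They are functions of the history, and we set them to zero after the last phase.

\begin{claim}\label{claim:output}
$\KL{W}{\mu}\le\E\sum_iJ_i$.
\end{claim}

\begin{claim}\label{claim:share}
In every phase and for every history, $J\le\frac23I$.
\end{claim}

The exploration reads each bit of $X$ and $Y$ exactly once. Its auxiliary random choices follow the same rules whatever the law of $(X,Y)$. The chain rule therefore gives
\[
\KL{X}{\mu}+\KL{Y}{\nu}=\KL{(X,Y)}{\mu\times\nu}=\E\sum_iI_i.
\]
Together with Claims~\ref{claim:output} and~\ref{claim:share}, this proves Theorem~\ref{thm:contraction}.

\subsubsection{Proofs of the claims}

\begin{proof}[Proof of Claim~\ref{claim:tilt}]
The history and $\tau$ determine $C$. By~\eqref{eq:invariant}, the ports of $C$ inspected in earlier phases agree, so exchanging $X$ and $Y$ on $C$ preserves the history. This exchange is a bijection from the pairs that produce $\tau$ with $X$ first to the pairs that produce $\tau$ with $Y$ first. By~\eqref{eq:swap}, it multiplies the probability of each pair by $(h'/h)^{\kappa(\tau)}$.
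\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:output}]
Imagine that in each phase we learn $\xi$ first, then the transcript one bit at a time, and the fair coin last. If $\xi=+$, the bits read at the nodes of $S_1$ are bits of $W$. If $\xi=-$, the same holds for $S_2$. This includes the ports outside $C$, on which $X$, $Y$ and $W$ all agree. Every bit of $W$ is revealed exactly once in this way.

Consider the $j$-th revealed bit of $W$. Let $r_j$ be the conditional probability of its observed value, given everything learned before it. Now fix the first $j-1$ revealed ports at their values in $W$, and condition on nothing else. Let $p_j$ and $s_j$ be the probabilities of the same observed value under the law of $W$ and under $\mu$, with this conditioning.

The chain rule holds for every order of the ports. Hence $\prod_jp_j$ and $\prod_js_j$ are the probabilities of the observed configuration under the law of $W$ and under $\mu$. Given the past, $p_j$ comes from a fixed probability distribution on the next bit, so $\E\log(p_j/r_j)\le0$. Therefore
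\[
\KL{W}{\mu}=\E\sum_j\log\frac{p_j}{s_j}\le\E\sum_j\log\frac{r_j}{s_j}.
\]

By definition, $r_j$ is the transition probability of $R_\xi$ at the current tree node. We check that $s_j$ is the transition probability of $Q_\xi$. Under $Q_\xi$, the bits in question are read from the configuration with law $\mu$, conditioned on the bits of $X$ from the earlier phases. Those bits differ from the corresponding bits of $W$ only at disagreeing ports. By~\eqref{eq:invariant}, no node factor or edge factor of $\mu$ involves both such a port and an uninspected port. So the two conditionings give the same law on the ports that are uninspected at the start of the phase.

Given the history, phase $i$ thus contributes $J_i$ to the last sum in expectation.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:share}]
Write $D_\pm=\KL{R_\pm}{Q_\pm}$. The relative entropy of the joint law $\frac12FQ_\xi$ with respect to the joint law $\frac12Q_\xi$ equals $\KL{\bar P}{\bar Q}$. Convexity and the chain rule give
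\[
I\ge\KL{\bar P}{\bar Q}\ge\tfrac12m_+D_++\tfrac12m_-D_-.
\]
By Claim~\ref{claim:tilt}, the ratio $Q_\pm/\bar Q$ lies in $[\mathrm{e}^{-2\delta},\mathrm{e}^{2\delta}]$. So does $m_\pm$, which is the mean of this ratio under $\bar P$.

The same claim shows that $(R_-,Q_-)$ arises from $(R_+,Q_+)$ as in Lemma~\ref{lem:stability}, with $\varphi=\kappa/2$ and $|\theta|=2\delta$. Since $\mathrm{e}^{400\delta}-1<0.11$, the lemma yields
\[
D_{S_2}(R_-\,\|\,Q_-)\le D_{S_2}(R_+\,\|\,Q_+)+0.11D_+,
\qquad
D_-\ge0.89D_+.
\]
The sets $S_1$ and $S_2$ partition the internal nodes. Consequently
\[
J\le\tfrac12\mathrm{e}^{2\delta}\cdot1.11D_+,
\qquad
I\ge\tfrac12\mathrm{e}^{-2\delta}\cdot1.89D_+,
\]
and $\mathrm{e}^{4\delta}\cdot1.11/1.89<2/3$.
\end{proof}

\section{From Crossovers to Local Sampling and Counting}\label{sec:local}

A \emph{local sampler} of cost $T$ is a random configuration $W$, defined as a function of a family of independent random variables, such that each state $W_v$ can be computed at cost at most $T$. The variables are generated when first read and then remembered, so the answers at different nodes are consistent.

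\subsection{Entropy Contraction $\implies$ Local Sampling}

\begin{theorem}\label{thm:sample}
Let $h\in(0,1]$ and $N=\Delta/(h\gamma)$. Every path system has a local sampler $W$ of cost $N^{O(\log N)}$ with $\KL{W}{\mu_h}\le\gamma n$.
\end{theorem}

The case $h=1$ is immediate, so assume $h<1$.

\subsubsection{The sampler}
Let $K=\lceil4000\log(1/h)\rceil$, and let $h_k=h^{k/K}$ for $0\le k\le K$. Let $\alpha\in(0,1/2]$ be a parameter to be chosen later, and put
\[
\ell=2\left\lceil\frac{\log(2/\alpha)}{\alpha}\right\rceil,
\qquad
\eta(a)=a\log\frac{\mathrm{e}q}{ah^2}\quad(0\le a\le1).
\]
The function $\eta$ is increasing and concave, with $\eta(0)=0$.

We define random configurations $W^{k,t}$ recursively. If $k=0$ or $t=0$, then $W^{k,t}$ is a sample from the product distribution $\mu_1$. Otherwise it is produced by the following steps, all with fresh randomness.
\begin{enumerate}
\item Take independent copies $X$ of $W^{k,t-1}$ and $Y$ of $W^{k-1,t-1}$.
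\item Mark each node independently with probability $\alpha$. At each marked node $v$, replace both $X_v$ and $Y_v$ by $o_v$.
\item Form the $(h_k,h_{k-1})$-crossover of the modified pair. The choice on each component uses a random variable stored at its smallest node.
\item On each component with more than $\ell$ nodes, replace the resulting state of every node $v$ by $o_v$.
\end{enumerate}
Steps 2 and 4 ensure that a long component never has to be traced to its end.

\begin{claim}\label{claim:reset}
Let $U,\tilde U$ be random configurations with $\tilde U_v\in\{U_v,o_v\}$ for all $v$. Suppose they differ in at most $an$ nodes in expectation, where $a\le1$. Then for every $k$,
\[
\KL{\tilde U}{\mu_{h_k}}\le\KL{U}{\mu_{h_k}}+n\,\eta(a).
\]
\end{claim}

\begin{claim}\label{claim:error}
$\KL{W^{k,t}}{\mu_{h_k}}\le4^kn\left[(5/6)^t\Delta\log(1/h)+5\eta(\alpha)\right]$.
\end{claim}

\subsubsection{Proofs of the claims}

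\begin{proof}[Proof of Claim~\ref{claim:reset}]
Let $p_v=\Pr[U_v\ne\tilde U_v]$. Replacing a state by $o_v$ does not decrease its probability under $\pi_v$, and it breaks at most two edges. Since $h\le h_k\le1$,
\[
-\E\log\mu_{h_k}(\tilde U)\le-\E\log\mu_{h_k}(U)+2\log(1/h)\sum_vp_v.
\]
By Fano's inequality,
\[
H(U)-H(\tilde U)\le\sum_vH(U_v\mid\tilde U_v)\le\sum_vp_v\log\frac{\mathrm{e}q}{p_v}.
\]
So the relative entropy increases by at most $\sum_v\eta(p_v)\le n\,\eta(a)$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:error}]
Write $e(k,t)$ for the left side. We have $e(0,t)=0$. Since $Z(h_k)\le1$ and $b\le\Delta n$, we also have $e(k,0)\le\Delta n\log(1/h)$.

Let $k,t\ge1$, and condition on the set $M$ of marked nodes. The modified configurations are then independent. By Claim~\ref{claim:reset}, Step 2 increases the error of each by at most $n\,\eta(|M|/n)$. Apply Theorem~\ref{thm:contraction} and average over $M$, using the convexity of relative entropy and the concavity of $\eta$. The error after Step 3 is at most
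\[
\tfrac23\big(e(k,t-1)+e(k-1,t-1)+2n\,\eta(\alpha)\big).
\]

Marking a node deletes its links and changes no other link. Suppose that $v$ lies in a component with more than $\ell$ nodes after Step 2. Then, in one of the two directions from $v$ along its original component, the next $\ell/2$ nodes are unmarked. The marks are independent of the original pair, so this has probability at most $2(1-\alpha)^{\ell/2}\le\alpha$. By Claim~\ref{claim:reset}, Step 4 adds at most $n\,\eta(\alpha)$ to the error. Hence
\[
e(k,t)\le\tfrac23\big(e(k,t-1)+e(k-1,t-1)\big)+3n\,\eta(\alpha).
\]
The claim follows by induction on $t$, because $\frac23(4^k+4^{k-1})=\frac56\cdot4^k$ and $3\le\frac56\cdot4^k$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:sample}}
Since $4^K=N^{O(1)}$, we can choose $t=O(\log N)$ and $\alpha=N^{-O(1)}$ so that Claim~\ref{claim:error} gives $\KL{W^{K,t}}{\mu_h}\le\gamma n$. Then $\ell=N^{O(1)}$.

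To compute the output of Steps 1--4 at a node $v$, follow the links from $v$ until the whole component has been found or $\ell+1$ of its nodes have been seen. In the second case the output is $o_v$. In the first case we know the smallest node and the ends of the component, which is all that Step 3 needs. Counting the nodes beyond the ends, this uses the states of $X$ and $Y$ at no more than $\ell+3$ nodes.

Each evaluation thus makes at most $2(\ell+3)$ recursive calls, and the recursion has depth $t$. The total number of calls is $N^{O(\log N)}$. The cost, including the lookup of remembered random variables, is polynomial in this number and in $\Delta$. \qed

\subsection{Local Sampling $\implies$ Approximate Counting}

\begin{theorem}\label{thm:count}
Let $h\in(0,1]$ and $N=\Delta/(h\epsilon)$. For every path system, $\frac1n\log Z(h)$ can be estimated within $\epsilon$ at cost $N^{O(\log N)}$.
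\end{theorem}

We first show that a small relative entropy per node controls the density of broken edges.

\begin{lemma}\label{lem:transport}
For every $h>0$ and every random configuration $W$,
\[
\left|\E\,b(W)-\mu_hb\right|\le2\sqrt{n\,\KL{W}{\mu_h}}.
\]
\end{lemma}

\begin{proof}
Let $X,Y\sim\mu_h$ be independent. Then $b(X)-b(Y)=\sum_C\big(b_C(X)-b_C(Y)\big)$. By~\eqref{eq:swap}, exchanging the components according to independent fair coins preserves the law of $(X,Y)$. It also multiplies the summands by independent signs. There are at most $n$ summands, each of absolute value at most $2$, so $2\Var_{\mu_h}b\le4n$.

This holds for every $h>0$, so the second derivative of $\theta\mapsto\log Z(h\mathrm{e}^\theta)$ is at most $2n$ everywhere. Hence $\log\mu_h\big(\mathrm{e}^{\theta(b-\mu_hb)}\big)\le n\theta^2$ for all real $\theta$. The variational formula for relative entropy gives
\[
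\theta\big(\E\,b(W)-\mu_hb\big)\le\KL{W}{\mu_h}+n\theta^2.
\]
Optimizing over $\theta$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Since $Z(1)=1$, differentiating $\log Z(h^\theta)$ gives
\[
\frac1n\log Z(h)=-\log(1/h)\int_0^1\frac{\mu_{h^\theta}b}{n}\,\mathrm{d}\theta.
\]
Let $L=1+\log(1/h)$ and $\gamma=(\epsilon/4L)^2$. Choose $\theta\in[0,1]$ and a node $v$ uniformly at random. Run the sampler of Theorem~\ref{thm:sample}, with parameters $h^\theta$ and $\gamma$, at $v$ and its neighbors. Record half the number of broken edges at $v$.

The recorded number lies in $[0,\Delta]$. By Lemma~\ref{lem:transport}, its mean is within $2\sqrt\gamma=\epsilon/(2L)$ of the integral. By Hoeffding's inequality, the average of $O(\Delta^2L^2/\epsilon^2)$ independent repetitions estimates the integral within $\epsilon/L$.
\end{proof}

\section{Ising Models and Eulerian Orientations}\label{sec:applications}

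Each model below is a path system with no broken edges allowed. Following Jerrum and Sinclair~\cite{JS}, we permit defects at a small weight and bound the resulting change.

It is convenient to give the states unnormalized positive weights. Let $T(h)$ be the partition function with these weights, so that $T(0)$ is the total weight of the configurations with no broken edge. The difference $\log T(h)-\log Z(h)$ is the sum of the logarithms of the normalizing constants of the nodes. This is an example of a \emph{local sum}: a sum over the vertices of the input graph of terms that have size $\mathrm{poly}(\Delta)$ and can be computed at cost $\mathrm{poly}(\Delta)$. A local sum can be estimated within $\epsilon n$ at cost $\mathrm{poly}(\Delta/\epsilon)$ by sampling vertices.

\subsection{The Ferromagnetic Ising Model}

Let $G=(V,E)$ have $n$ vertices and maximum degree at most $\Delta$. For parameters $w_e,z_v\in[0,1]$, define
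\[
\ZI=\sum_{\sigma\in\{\pm1\}^V}\ \prod_{uv\in E:\,\sigma_u\ne\sigma_v}w_{uv}\prod_{v:\,\sigma_v=-1}z_v.
\]
A coupling $\beta_e\ge0$ corresponds to $w_e=\mathrm{e}^{-2\beta_e}$, and zero external field corresponds to $z_v=1$. We have divided out the weight of the all-plus configuration. Thus $1\le\ZI\le2^n$ at every temperature, including zero.

\begin{theorem}\label{thm:ising}
The quantity $\frac1n\log\ZI$ can be estimated within $\epsilon$ at cost $(\Delta/\epsilon)^{O(\log(\Delta/\epsilon))}$.
\end{theorem}

\begin{proof}
Let $x_e=\frac{1-w_e}{1+w_e}$ and $y_v=\frac{1-z_v}{1+z_v}$. The high-temperature expansion, which is valid at all temperatures, states that
\begin{equation}\label{eq:expansion}
\ZI=\frac{2^n}{\prod_e(1+x_e)\prod_v(1+y_v)}\ \sum_{F\subseteq E}\ \prod_{e\in F}x_e\prod_{v:\,\deg_F(v)\text{ odd}}y_v.
\end{equation}

We express the last sum as a path system of maximum degree $3$. Replace each vertex $v$ by a path of nodes $v_0,v_1,\dots,v_\Delta$, and attach the $i$-th edge of $v$ to $v_i$. Give each port $p$ a weight $a_p\in[0,1]$. It is $y_v$ for the single port of $v_0$, it is $\sqrt{x_e}$ for the two ports of an original edge $e$, and it is $1$ otherwise.

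The node $v_0$ may assign either bit to its port. Every other node must assign an even number of ones. The weight of a state is the product of $a_p$ over its ports with bit one, and states of weight zero are deleted. Two states of a node differ in at most two ports, as required.

In a configuration with no broken edge, the original edges carrying ones form a set $F$. The bits on each path are determined by $F$, and the bit at $v_0$ is the parity of $\deg_F(v)$. Hence $T(0)$ is the sum in~\eqref{eq:expansion}.

To compare $T(h)$ with $T(0)$, give each node $v_0$ the sign $+1$ and give all other nodes independent uniform signs. Let $A_p$ be $a_p$ times the sign of the node of $p$. Averaging over the signs enforces the parity constraints, so
\[
T(h)=\E\prod_{\{p,p'\}}\big(1+A_pA_{p'}+h(A_p+A_{p'})\big),
\]
where the product is over the edges of the path system. Since $(1+A_p)(1+A_{p'})$ and $(1-A_p)(1-A_{p'})$ are nonnegative, we have $|A_p+A_{p'}|\le1+A_pA_{p'}$. For $h\le1$, each factor therefore lies between $0$ and $1+h$ times its value at $h=0$. There are at most $2\Delta n$ edges, so
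\[
T(0)\le T(h)\le(1+h)^{2\Delta n}\,T(0).
\]

Take $h=\epsilon/(6\Delta)$. Then $\log\ZI$ is within $\epsilon n/3$ of $\log Z(h)$ plus a local sum. The path system has $(\Delta+1)n$ nodes, and a query to it is answered with $O(1)$ queries to $G$. Apply Theorem~\ref{thm:count} with accuracy $\epsilon/(3(\Delta+1))$, and estimate the local sum within $\epsilon n/3$.
\end{proof}

\subsection{The Transverse-Field Ising Model}

Place a qubit at each vertex of $G$, and let $\sigma^x_v,\sigma^z_v$ be the Pauli operators. For $J_{uv},\Gamma_v\in[0,1]$, put
\[
A=\sum_{uv\in E}J_{uv}\,\sigma^z_u\sigma^z_v,\qquad B=\sum_{v\in V}\Gamma_v\,\sigma^x_v.
\]
The ground-state energy $E_0$ is the smallest eigenvalue of $-(A+B)$.

\begin{corollary}\label{cor:quantum}
A classical algorithm estimates $E_0/n$ within $\epsilon$ at cost $(\Delta/\epsilon)^{O(\log(\Delta/\epsilon))}$.
\end{corollary}

We use Suzuki's mapping to a classical ferromagnet~\cite{Suz}, as in Bravyi's polynomial-time algorithm~\cite{Bra}. Here the number of time slices must not depend on $n$, so we include the error estimate. It is of the commutator type studied in~\cite{CSTWZ}.

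\begin{proof}
Let $\beta=3/\epsilon$. The space has dimension $2^n$, so $\beta^{-1}\log\tr\,\mathrm{e}^{\beta(A+B)}$ is within $\epsilon n/3$ of $-E_0$.

For $0\le s\le1/\Delta$, let $U(s)=\mathrm{e}^{sA}\mathrm{e}^{sB}\mathrm{e}^{-s(A+B)}$. Then
\[
U'(s)=\mathrm{e}^{sA}\left(A-\mathrm{e}^{sB}A\,\mathrm{e}^{-sB}\right)\mathrm{e}^{-sA}\,U(s).
\]
An edge $uv$ contributes to the bracket an operator of norm $O(s)$ that acts only on $u$ and $v$. The terms of $A$ commute, and at most $2\Delta$ of them touch $u$ or $v$. Conjugation by $\mathrm{e}^{sA}$ thus increases this norm by a factor of at most $\mathrm{e}^{4s\Delta}=O(1)$. By Gr\"onwall's inequality, both $\|U(s)\|$ and $\|U(s)^{-1}\|$ are at most $\exp(O(s^2\Delta n))$.

Since $\mathrm{e}^{sA}\mathrm{e}^{sB}=U(s)\,\mathrm{e}^{s(A+B)}$, the ordered singular values of $\mathrm{e}^{sA}\mathrm{e}^{sB}$ and of $\mathrm{e}^{s(A+B)}$ agree up to this factor. Set $s=\beta/(2r)$ and sum their $2r$-th powers. This gives
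\[
\left|\log\tr\big(\mathrm{e}^{2sA}\mathrm{e}^{2sB}\big)^r-\log\tr\,\mathrm{e}^{\beta(A+B)}\right|=O(\beta^2\Delta n/r).
\]
For a suitable integer $r=O(\Delta/\epsilon^2)$ with $r\ge3$, we have $s\le1/\Delta$ and the error is at most $\beta\epsilon n/3$.

Expanding the trace in the eigenbasis of the operators $\sigma^z_v$ gives
\[
\tr\big(\mathrm{e}^{2sA}\mathrm{e}^{2sB}\big)^r=\ZI\cdot\prod_{e\in E}\mathrm{e}^{\beta J_e}\prod_{v\in V}\cosh^r(2s\Gamma_v).
\]
Here $\ZI$ is the zero-field partition function on the Cartesian product of $G$ with a cycle of length $r$. The copies of an edge $e$ have parameter $\mathrm{e}^{-4sJ_e}$, and the edges of the cycle at $v$ have parameter $\tanh(2s\Gamma_v)$. This graph has $nr$ vertices and degree at most $\Delta+2$.

Theorem~\ref{thm:ising}, with accuracy $1/(2r)$, estimates $\beta^{-1}\log\ZI$ within $\epsilon n/6$. The logarithm of the remaining factors, divided by $\beta$, is a local sum, which we also estimate within $\epsilon n/6$.
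\end{proof}

\subsection{Eulerian Orientations}

Suppose that every vertex $v$ of $G$ has even degree $d_v\le\Delta$. Let $\EO(G)$ be the number of orientations in which every $v$ has out-degree $d_v/2$.

\begin{theorem}\label{thm:ice}
The quantity $\frac1n\log\EO(G)$ can be estimated within $\epsilon$ at cost $(\Delta/\epsilon)^{O(\log(\Delta/\epsilon))}$.
\end{theorem}

We need a known inequality (see Csikv\'ari and Imolay~\cite{CI}), and we include its short proof. For $c\in\mathbb{Z}^V$, let $N_G(c)$ count the orientations in which out-degree minus in-degree equals $c_v$ at every $v$.

\begin{lemma}\label{lem:orientations}
If all degrees of $G$ are even, then $N_G(c)\le N_G(0)$ for every $c$.
\end{lemma}

\begin{proof}
We use induction on the number of edges. Take an orientation counted by $N_G(c)$ and one counted by $N_G(-c)=N_G(c)$. On the set $F$ of edges where they agree, they form an Eulerian orientation. On the remaining edges, the first has imbalance $c$. Conversely, these data determine the pair. Hence
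\[
N_G(c)^2-N_G(c)=\sum_{\emptyset\ne F\subseteq E}N_F(0)\,N_{G-F}(c).
\]
If $N_F(0)>0$, then $G-F$ has even degrees. By induction, the right side is at most its value at $c=0$, which is $N_G(0)^2-N_G(0)$. Since $N_G(0)\ge1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ice}]
We use Schrijver's reduction to perfect matchings~\cite{Sch}. The bipartite graph $G'$ has one node for each edge of $G$, and $d_v/2$ \emph{slots} for each vertex $v$. The node of an edge is adjacent to all slots of its two endpoints. So $G'$ has at most $\Delta n$ nodes and maximum degree at most $\Delta$. A perfect matching orients each edge away from the vertex whose slot it uses. The number of perfect matchings is therefore
\[
\mathrm{pm}(G')=\EO(G)\prod_v(d_v/2)!.
\]

For every set $S$ of nodes, $\mathrm{pm}(G'-S)\le\mathrm{pm}(G')$. Indeed, fix an orientation of the edges of $G$ whose nodes lie in $S$. A perfect matching of $G'-S$ completes it to an orientation of $G$, and the out-degrees do not depend on the matching. By Lemma~\ref{lem:orientations}, there are at most $\EO(G)$ such orientations. Each comes from at most $\prod_v(d_v/2)!$ matchings.

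Make $G'$ a path system in which a state assigns the bit one to exactly one port and has weight $1$. Then $T(0)=\mathrm{pm}(G')$. In any configuration, the edges carrying two ones form a matching. If $S$ is its set of unmatched nodes, exactly $|S|$ edges are broken, and at most $\Delta^{|S|}$ configurations give this matching. Hence
\[
T(0)\le T(h)\le\sum_S(\Delta h)^{|S|}\,\mathrm{pm}(G'-S)\le(1+\Delta h)^{\Delta n}\,T(0).
\]

With $h=\epsilon/(3\Delta^2)$, the number $\log\EO(G)$ is within $\epsilon n/3$ of $\log Z(h)$ plus a local sum. To sample nodes uniformly, assign each slot to its vertex and each edge node to its smaller endpoint. Then add isolated nodes until every vertex has exactly $2\Delta$ nodes. This does not change $Z(h)$. Theorem~\ref{thm:count}, with accuracy $\epsilon/(6\Delta)$, completes the proof.
\end{proof}

\section{Conclusion}

Estimating the free energy of the ferromagnetic Ising model requires radius $\Omega(1/\epsilon)$, yet a quasi-polynomial number of queries is enough. The two facts are compatible because a crossover moves information along a path of polynomial length, and only logarithmically many rounds of crossovers are needed.

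Three questions remain. First, is the query complexity of the Ising free energy polynomial in $1/\epsilon$? Our recursion pays a polynomial factor at each of logarithmically many levels, so a different way of evaluating it would be needed. Second, our sampler is accurate only on average over the nodes. Can the marginal at a prescribed node of a path system be estimated at a similar cost? Third, the contraction theorem uses the fact that an exchange moves at most two defects. Is there a useful version for models, such as the random-cluster model, in which the disagreements between two configurations branch?

\end{document}
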